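\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\vr}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\St}{\mathbb S}
\newcommand{\En}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\iO}{\int_\Omega}
\newcommand{\dTV}{d_{\rm TV}}

\title{Exponential mixing for three-dimensional compressible fluid flows\\
driven by stochastic forcing in an open channel}
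\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study weak solutions of the three-dimensional barotropic Navier--Stokes system
in a channel with inflow and outflow, driven by a non-degenerate force that is
white in time. If the pressure grows like $\vr^\gamma$ at infinity with
$\gamma>5$, every Markov selection has a unique invariant measure and converges to
it exponentially fast in total variation. Uniqueness holds already for $\gamma>3$.
The initial data, the size of the noise, and the Mach and Reynolds numbers are
arbitrary, and vacuum is allowed. The proof uses no regularity theory for weak
solutions. Instead, a regular flow is steered onto a given weak solution behind a
front that sweeps the channel, at a finite Cameron--Martin cost.
\end{abstract}

\section{Problem formulation}

Let $\Omega=(0,1)\times\T^2$, where $\T=\R/\mathbb Z$. The density $\vr$ and the
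velocity $u$ of a randomly stirred viscous fluid in $\Omega$ obey
\begin{gather}
{\rm d}\vr+\Div(\vr u)\,{\rm d}t=0,\label{p1}\\
{\rm d}(\vr u)+\big(\Div(\vr u\otimes u)+\nabla p(\vr)-\Div\St(\nabla u)\big)\,{\rm d}t
=\vr\,{\rm d}w,\label{p2}
\end{gather}
where $\St(\nabla u)=\nu(\nabla u+\nabla^tu-\frac23\Div u\,\mathbb I)+\eta\Div u\,\mathbb I$,
$\nu>0$, $\eta\ge0$. The fluid enters through $\Gamma_0=\{x_1=0\}$ and leaves
through $\Gamma=\{x_1=1\}$ at a given speed $U>0$:
\begin{equation}\label{p3}
u|_{\partial\Omega}=Ue_1,\qquad \vr|_{\Gamma_0}=1 .
\end{equation}
The pressure $p\in C^1[0,\infty)\cap C^2(0,\infty)$ satisfies
\begin{equation}\label{p4}
p(0)=0,\qquad p'>0\ \text{on }(0,\infty),\qquad
\lim_{\vr\to\infty}\vr^{1-\gamma}p'(\vr)\in(0,\infty),\qquad\gamma>3 .
\end{equation}
The driving process is $w(t)=tf+W(t)$, where $W$ is a Wiener process in
$E=(W^{3,2}\cap W^{1,2}_0)(\Omega;\R^3)$. Denoting by $\mathcal H$ the
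Cameron--Martin space of $W(1)$, we assume that
\begin{equation}\label{p5}
W^{M,2}_0(\Omega;\R^3)\hookrightarrow\mathcal H\ \text{ for some integer }M\ge3,
\qquad f\ \text{lies in the closure of }\mathcal H\text{ in }E .
\end{equation}

For the \emph{incompressible} system in three dimensions, the possible
non-uniqueness of weak solutions does not prevent an ergodic theory. Da Prato and
Debussche \cite{DD} constructed a uniquely ergodic, strongly mixing Markov
selection. Flandoli and Romito \cite{FR} proved the strong Feller property for all
selections, and Odasso \cite{Od} obtained exponential mixing. These results rely on
parabolic smoothing of the whole state.

Feireisl, Maslowski and Novotn\'y \cite{FMN} drew attention to the lack of a
comparable theory for \emph{compressible} fluids, and solved (\ref{p1}), (\ref{p2})
path by path under the no-slip condition. Martingale solutions \cite{BH},
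stationary solutions \cite{BFHM} and Markov selections \cite{BFH} were constructed
later. Invariant measures are known to exist for some one-dimensional models
\cite{CGT,DPS}. For flows with inflow and outflow, weak solutions were obtained in
\cite{CJN}, and the ergodic hypothesis is discussed in \cite{FFH}. None of these
works shows that the long time statistics are independent of the initial state, and
we know of no such result for three-dimensional flows with a large force. The
obstruction is equation (\ref{p1}), which is neither smoothing nor forced.

\subsection{Weak formulation}

Put $v=u-Ue_1$ and, following \cite{FMN}, $z=v-w$. We write $L=\Div\St(\nabla\,\cdot)$ and
\[
P(\vr)=\vr\int_1^\vr\frac{p(s)}{s^2}\,{\rm d}s,\qquad
H(\vr|r)=P(\vr)-P'(r)(\vr-r)-P(r),\qquad H(\vr)=H(\vr|1),
\]
\[
q(\vr)=p(\vr)-p(1),\qquad e=\tfrac12\vr|z|^2+H(\vr),\qquad
|w|_\tau=\sup_{t\le\tau}\|w(t)\|_E .
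\]
The \emph{state} is $X=(\vr,m)$ with $m=\vr v$. The state space $\X$ consists of
the pairs with $\vr\ge0$, $m=0$ on $\{\vr=0\}$, and
\[
\En(X)=\iO\Big(\frac{|m|^2}{2\vr}+H(\vr)\Big)<\infty .
\]
It carries the metric induced by $(\vr,m/\sqrt\vr)\in L^\gamma\times L^2$.

Let $w:[0,\infty)\to E$ be right-continuous and locally bounded, with $w(0)=0$.
Consider a pair $(\vr,v)$ such that $X(0)=X_0$ and, on bounded time intervals,
\[
\vr\in C(L^2),\quad \vr z\in C_{\rm weak}(L^{3/2}),\quad e\in L^\infty(L^1),\quad
v\in L^2(W^{1,2}_0),\quad p(\vr)\in L^{4/3}(L^{4/3}).
\]
A positive Lipschitz function $\vp$ on $[s,\tau]\times\overline\Omega$ is an
\emph{admissible weight} if, for some $K>0$,
\begin{equation}\label{adm}
\iO\St(\nabla y):\nabla(\vp(t)y)+K\iO\vr(t)|y|^2\ge K^{-1}\|y\|_{W^{1,2}}^2
\quad\text{for all }y\in W^{1,2}_0(\Omega;\R^3),\ t\in[s,\tau].
\end{equation}
We call $(\vr,v)$ a \emph{weak solution} if it has the following three properties.

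\begin{enumerate}
\item \textsc{Equation of continuity.} There is
$0\le\vr_\Gamma\in L^\gamma_{\rm loc}([0,\infty)\times\Gamma)$ such that
\begin{equation}\label{w1}
\Big[\iO b(\vr)\vp\Big]_0^\tau
+U\!\int_0^\tau\!\Big(\int_\Gamma b(\vr_\Gamma)\vp-\int_{\Gamma_0}b(1)\vp\Big)
=\int_0^\tau\!\!\iO\Big(b(\vr)(\partial_t\vp+u\cdot\nabla\vp)
+\big(b(\vr)-\vr b'(\vr)\big)\vp\Div v\Big)
\end{equation}
for all $\tau$ and all Lipschitz $\vp$, where $b(\vr)=\vr$, or $b\in C^1[0,\infty)$
and $b'$ has compact support.

\item \textsc{Momentum equation.} For all $\tau$ and all Lipschitz fields $\phi$
vanishing on $\partial\Omega$,
\begin{equation}\label{w2}
\Big[\iO\vr z\cdot\phi\Big]_0^\tau=\int_0^\tau\!\!\iO\Big(\vr z\cdot(\partial_t\phi+u\cdot\nabla\phi)
+p(\vr)\Div\phi-\St(\nabla v):\nabla\phi-\vr(u\cdot\nabla w)\cdot\phi\Big).
\end{equation}

\item \textsc{Energy inequality.} For a.a.\ $s\ge0$, including $s=0$, for all
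$\tau>s$, and for all weights $\vp$ admissible on $[s,\tau]$,
\begin{multline}\label{w3}
\Big[\iO\vp e\Big]_s^\tau+U\int_s^\tau\!\!\int_\Gamma\vp H(\vr_\Gamma)
+\int_s^\tau\!\!\iO\St(\nabla v):\nabla(\vp z)\\
\le\int_s^\tau\!\!\iO\Big(e(\partial_t\vp+u\cdot\nabla\vp)+q(\vr)z\cdot\nabla\vp
-\vp\,q(\vr)\Div w-\vp\,\vr(u\cdot\nabla w)\cdot z\Big).
\end{multline}
\end{enumerate}

\begin{Remark}\label{R1}
(a) The weight $\vp=1$ is always admissible and gives the usual energy inequality.
If $\vr(t)>0$ a.e.\ for each $t$, a compactness argument shows that all positive
weights are admissible. Then (\ref{w3}) is a local energy inequality in the spirit
of \cite{CKN}. Condition (\ref{adm}) is imposed because velocities need not converge
strongly in vacuum. The fluxes in (\ref{w3}) are integrable by (\ref{int}) below.

(b) Extend $v$ by zero to $\R\times\T^2$. Extend $\vr$ by
$\vr_\Gamma(t-(x_1-1)/U,x_2,x_3)$ for $1<x_1<1+Ut$, and by $1$ elsewhere. Then
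(\ref{w1}) with $b(\vr)=\vr$ is the equation of continuity on $\R\times\T^2$. By
\cite{DL}, it implies (\ref{w1}) for the other functions $b$, as well as $\vr\in C(L^2)$.

(c) The system (\ref{w1})--(\ref{w3}) is unchanged if a fixed $w_*\in E$ is
subtracted from $w$ and added to $z$. To see this, test (\ref{w1}) with
$w_*\cdot\phi$ and $\frac12\vp|w_*|^2$, and (\ref{w2}) with $\vp w_*$. Thus weak
solutions can be concatenated at any time. Moreover, for a.a.\ $s$ the shifted pair
is a weak solution starting from $X(s)$ and driven by $w(s+\cdot)-w(s)$.
\end{Remark}

A \emph{martingale solution} starting from $X_0$ is a probability measure $\PP$ on
the continuous paths $t\mapsto(w,\vr,\vr z,\int_0^tv)\in E\times W^{-2,2}(\Omega;\R^7)$
with two properties. First, $w(t)-tf$ is a Wiener process with the given covariance
relative to the canonical filtration $(\mathcal F_t)$. Second, almost every path is
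a weak solution starting from $X_0$.

A \emph{Markov selection} is a Borel family $(\PP_{X_0})_{X_0\in\X}$ of martingale
solutions whose transition function $P_t(X_0,A)=\PP_{X_0}(X(t)\in A)$ satisfies, for
every $X_0$,
\begin{equation}\label{mark}
\PP_{X_0}\big(X(s+t)\in A\,|\,\mathcal F_s\big)=P_t(X(s),A)
\quad\text{for a.a. }s\ge0,\text{ all }t\ge0\text{ and all Borel }A\subset\X.
\end{equation}
This is the almost sure Markov property used in \cite{FR,BFH}. A probability measure
$\mu$ on $\X$ is \emph{invariant} if $\mu P_t=\mu$ for all $t$. We write
$\dTV(\mu,\mu')=\sup_A|\mu(A)-\mu'(A)|$.

\subsection{Main results}

\begin{Theorem}\label{T1}
Let $\nu>0$, $\eta\ge0$, $U>0$, and assume (\ref{p4}), (\ref{p5}).
\begin{enumerate}
\item[(i)] Markov selections exist.
\item[(ii)] For every $R$ and every sufficiently large $T$ there is $\alpha>0$ such
that any two martingale solutions with initial energies at most $R$ satisfy
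\[
\dTV\big(\operatorname{law}X(t),\operatorname{law}X'(t)\big)\le1-\alpha
\quad\text{for }t\in[T,T+1].
\]
Every Markov selection has at most one invariant measure.
\item[(iii)] If $\gamma>5$, every Markov selection has an invariant measure $\mu$, and
\[
\dTV\big(P_t(X_0,\cdot),\mu\big)\le C\exp\Big(\beta\big(1+\En(X_0)\big)^{1-2/\gamma}-ct\Big)
\quad\text{for all }X_0\in\X,\ t\ge0.
\]
The positive constants $C,c,\beta$ do not depend on the selection.
\end{enumerate}
\end{Theorem}

The exponent $\gamma$ restricts only the behaviour of $p$ as $\vr\to\infty$. The
Tait law for water, with $\gamma\approx7$, is covered. As in the incompressible
theory, we do not know whether $\mu$ depends on the selection. The speed $U$ may be
arbitrarily small, but we do not treat the closed container $U=0$. Convergence in
total variation should not be expected there, since jumps of the density can
persist for all time \cite{Ho}.

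A selection need not depend continuously on $X_0$. It is therefore useless to bring
two solutions close together: their laws have to overlap. To achieve this, we add a
feedback force to a \emph{regular} flow so that it follows a given \emph{weak}
solution of small energy. The feedback acts on cubes that become smaller near a
front, and the front crosses the channel at speed $U/2$. We estimate the relative
energy with a weight that is singular at the front. Since the regular flow overtakes
the front, transport has the favourable sign. Since the weight is a high power of
the distance, the supercritical energy fluxes are of lower order and the feedback is
bounded in $W^{M,2}_0$. Girsanov's theorem then removes the feedback.

Several ingredients have a history. Feedback combined with Girsanov's theorem is a
standard tool, see \cite{GMR,Wa}, and feedback by local averages comes from data
assimilation \cite{AOT}. Weights moving with the mean flow were used to control
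smooth compressible flows in \cite{EGG}. The relative energy is that of \cite{FJN}.

Section \ref{S2} contains the theory for a fixed path $w$. The synchronization
argument is in Section \ref{S3}. Theorem \ref{T1} is proved in Section \ref{S4}, and
Section \ref{S5} gives an example and a consequence. Throughout, $a\lesssim b$ means
$a\le Cb$, and $\|\cdot\|_s$ is the norm of $L^s(\Omega)$.

\section{Weak solutions for irregular forcing}\label{S2}

\subsection{Uniform bounds}

Put $D(t)=\|\nabla v(t)\|_2^2$. Since $\iO\St(\nabla y):\nabla y\ge\nu\|\nabla y\|_2^2$
on $W^{1,2}_0$, inequality (\ref{w3}) with $\vp=1$ yields
\begin{equation}\label{ub}
\iO e(\tau)+U\int_s^\tau\!\!\int_\Gamma H(\vr_\Gamma)+\frac\nu2\int_s^\tau D
\le\iO e(s)+C\big(|w|_\tau+|w|_\tau^2\big)\int_s^\tau\Big(1+\iO e\Big).
\end{equation}
By Gronwall's lemma, the left-hand side is bounded in terms of $\En(X_0)$, $\tau$
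and $|w|_\tau$. We call these the \emph{energy bounds}. They control $\vr|z|^2$ in
$L^\infty(L^1)\cap L^1(L^{3\gamma/(\gamma+3)})$, hence in $L^{5/3-1/\gamma}$ in
space-time, and $\frac53-\frac1\gamma>\frac43$. We shall also use the interpolation
inequality
\begin{equation}\label{int}
\|F\|_{L^2(L^{6/5})}^2\le\|F\|_{L^\infty(L^1)}^{2/3}\int\!\!\iO|F|^{4/3}.
\end{equation}

\subsection{Pressure estimates}

Fix $\sigma\in(2,3)$ so close to $3$ that
\begin{equation}\label{sig}
\frac1\sigma\le\frac23-\frac1\gamma,\qquad\frac1\sigma\le\frac13+\frac1{\gamma+2},
\qquad\text{and put}\quad\kappa=\frac12-\frac\sigma6>0 .
\end{equation}
Let $\mathcal BF$ be the velocity in the Stokes problem with no force, zero boundary
values and divergence $F-\iO F$. The $L^s$ theory of the Stokes system and duality
give, for $1<s<\infty$,
\[
\|\mathcal BF\|_{W^{1,s}}\lesssim\|F\|_s,\qquad
\|\mathcal BF\|_s\lesssim\|F\|_{(W^{1,s'}(\Omega))^*}.
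\]

\begin{Lemma}\label{Lp}
Let $\chi$ be Lipschitz on $[0,\tau]\times\overline\Omega$, with support $\Sigma$.
Let $b\in C^1[0,\infty)$ have compactly supported derivative. Put $F=\chi b(\vr)$ and
\[
B=\sup_{t\le\tau}\big\|1_\Sigma\big(|b(\vr)|+|\vr b'(\vr)|\big)\big\|_\sigma
+\|1_\Sigma b(\vr_\Gamma)\|_{L^2((0,\tau)\times\Gamma)}+|b(1)| .
\]
Then every weak solution satisfies
\[
\Big|\int_0^\tau\!\!\iO p(\vr)\Big(F-\iO F\Big)\Big|\le C_\tau\|\chi\|_{W^{1,\infty}}B
\Big[\big(1+\sup_{t\le\tau}\|\vr\|_\gamma\big)\Big(1+|w|_\tau^2+\int_0^\tau D\Big)
+\sup_{t\le\tau}\|\vr z\|_{3/2}\Big].
\]
The last term can be omitted if $\chi$ vanishes at $t=0$ and $t=\tau$.
\end{Lemma}

\begin{proof}
Let $\phi=\mathcal BF$ and $1/a=1/\sigma+1/6$. Equation (\ref{w1}) expresses
$\partial_tF$ as a functional on $W^{1,a'}(\Omega)$. This space embeds into
$L^2(\partial\Omega)$ and into $L^s(\Omega)$ with $1/s=1/2-1/\sigma$. Hence
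\[
\|\phi\|_{L^\infty(W^{1,\sigma})}\lesssim\|\chi\|_\infty B,\qquad
\|\partial_t\phi\|_{L^2(L^a)}+\|u\cdot\nabla\phi\|_{L^2(L^a)}
\lesssim\|\chi\|_{W^{1,\infty}}B\Big(1+\int_0^\tau D\Big)^{1/2}.
\]
By (\ref{sig}), $\|\vr z\|_{a'}\le\|\vr\|_\gamma\|z\|_6$. Furthermore
$\nabla\phi\in L^\infty(L^s)$ for all finite $s$, and $p(\vr)$ is integrable to a
power greater than one. So, by density, $\phi$ may be used in (\ref{w2}), and
H\"older's inequality gives the claim.
\end{proof}

Let $0\le\chi\le1$ and
\[
h=\sup_{t\le\tau}\iO1_\Sigma\,\vr^\gamma1_{\{\vr>3\}}
+\int_0^\tau\!\!\int_\Gamma1_\Sigma\,\vr_\Gamma^\gamma1_{\{\vr_\Gamma>3\}}.
\]
Apply Lemma \ref{Lp} to truncations increasing to $b(\vr)=(\vr-3)_+^{\gamma/\sigma}$,
for which $B\lesssim h^{1/\sigma}$. With a constant that depends on the energy
bounds, we find
\begin{equation}\label{pr1}
\int_0^\tau\!\!\iO\chi\,\vr^{\gamma(1+1/\sigma)}1_{\{\vr>4\}}
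\lesssim\|\chi\|_{W^{1,\infty}}h^{1/\sigma}.
\end{equation}
In particular, $p(\vr)$ is bounded in $L^{1+1/\sigma}$, and $1+1/\sigma>4/3$. For
$F=\chi\vr^\gamma1_{\{\vr>4\}}$ we have
$\iint F^{4/3}\le(\iint F)^{1-\sigma/3}(\iint F^{1+1/\sigma})^{\sigma/3}$. Thus
(\ref{int}) and (\ref{pr1}) give
\begin{equation}\label{pr2}
\|\chi\,\vr^\gamma1_{\{\vr>4\}}\|_{L^2(0,\tau;L^{6/5})}
\lesssim\big(1+\|\chi\|_{W^{1,\infty}}\big)\,h^{1/2+\kappa}.
\end{equation}

\subsection{Weak sequential stability}

\begin{Proposition}\label{Ps}
Let $X_{0,n}\to X_0$ in $\X$, and let $w_n\to w$ in $E$ locally uniformly in time.
Any sequence of corresponding weak solutions has a subsequence such that, on bounded
time intervals,
\[
\vr_n\to\vr\text{ in }C_{\rm weak}(L^\gamma),\qquad
\vr_nz_n\to\vr z\text{ in }C_{\rm weak}(L^{3/2}),\qquad
v_n\rightharpoonup v\text{ in }L^2(W^{1,2}_0),
\]
where $(\vr,v)$ is a weak solution with data $X_0$, $w$.
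\end{Proposition}

\begin{proof}
For the two equations we follow Lions \cite{Li}, see also \cite{FNP} and
\cite[Section 2]{FMN}. The stated convergences follow from the energy bounds and
(\ref{w1}), (\ref{w2}). As $L^{3/2}$ embeds compactly into $W^{-1,2}$, the products
$\vr_nz_n\otimes u_n$ and $\vr_n|z_n|^2$ converge weakly to $\vr z\otimes u$ and
$\vr|z|^2$. In view of (\ref{pr1}), we have the effective viscous flux identity in
$\Omega$,
\[
\big(\tfrac43\nu+\eta\big)\big(\overline{\vr\Div v}-\vr\Div v\big)
=\overline{p(\vr)\vr}-\overline{p(\vr)}\,\vr\ge0,
\]
where bars denote weak limits. Its proof is local. The only changes are that $\vr z$
replaces $\vr u$ in the commutator, and that the force is $-\vr u\cdot\nabla w$. We
now compare the equations for $\vr_n\log\vr_n$ and $\vr\log\vr$ on $\R\times\T^2$,
see Remark \ref{R1}(b). This gives $\int(\overline{\vr\log\vr}-\vr\log\vr)(t)\le0$.
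Hence $\vr_n\to\vr$ strongly in $L^1$, and the limit satisfies (\ref{w1}), (\ref{w2}).

It remains to prove (\ref{w3}). The functions $\sqrt{\vr_n}z_n$ converge weakly in
$L^2$ and their norms converge, so they converge strongly. Therefore $e_n\to e$ and
$p(\vr_n)\to p(\vr)$ in $L^{4/3}$, and in $L^2(L^{6/5})$ by (\ref{int}). So the
right-hand side of (\ref{w3}) converges. We may assume that $e_n(s)\to e(s)$ in
$L^1$ for a.a.\ $s$, including $s=0$. The terms with $e(\tau)$ and $\vr_\Gamma$ are
lower semicontinuous by convexity.

The map $y\mapsto|y|^2$ is compact from $W^{1,2}$ to $L^{3/2}$, whence
\begin{equation}\label{open}
\sup_t\Big|\iO(\vr_n-\vr)(t)|y|^2\Big|\le o(1)\|y\|_{W^{1,2}}^2 .
\end{equation}
Thus a weight admissible for $\vr$ is admissible for $\vr_n$ when $n$ is large.
Relation (\ref{open}) also gives $\iint\vr|z_n|^2\to\iint\vr|z|^2$. The quadratic
form on the left of (\ref{adm}) is non-negative, hence weakly lower semicontinuous.
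Consequently
\begin{equation}\label{lsc}
\liminf_{n\to\infty}\int_s^\tau\!\!\iO\St(\nabla z_n):\nabla(\vp z_n)
\ge\int_s^\tau\!\!\iO\St(\nabla z):\nabla(\vp z).
\end{equation}
The remaining viscous term is linear in $z_n$.
\end{proof}

\subsection{Existence}

\begin{Proposition}\label{Pe}
For $w=0$ and every $X_0\in\X$ there is a weak solution. It can be chosen as a Borel
function of $X_0$.
\end{Proposition}

\begin{proof}
By Proposition \ref{Ps}, the set of solutions is compact and upper semicontinuous in
$X_0$, so the second claim follows from the first \cite[Section 12.1]{SV}. By
concatenation and Proposition \ref{Ps}, it is enough to work on $[0,1]$ with data
such that $\vr_0>0$ and $\vr_0-1,v_0\in C_c^\infty(\Omega)$.

Embed $\Omega$ into the torus $\mathcal T=(\R/(U+3)\mathbb Z)\times\T^2$, extending
$\vr_0$ by $1$ and $v$ by $0$. Let $[\,\cdot\,]_\delta$ be an even spatial
mollifier, and let $k=\gamma+2$. Consider
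\begin{align*}
&\partial_t\vr+\Div j=0,\qquad j=\vr(Ue_1+[v]_\delta)-\ep\nabla\vr&&\text{in }\mathcal T,\\
&\vr\,\partial_tv+j\cdot\nabla v+\nabla[p(\vr)]_\delta+\lambda|v|^{k-2}v=Lv,
\qquad v|_{\partial\Omega}=0&&\text{in }\Omega .
\end{align*}
For a given $v\in L^2(L^2)$, the first equation has a positive solution that is
smooth in $x$. For given $\vr$ and $j$, the second is a parabolic system with a
monotone gradient nonlinearity. Testing by $\partial_tv$ bounds its solution in
$W^{1,2}(L^2)\cap L^\infty(W^{1,2}_0\cap L^k)$. Schauder's theorem gives a local
solution of the coupled system. It satisfies on $\mathcal T$
\begin{multline}\label{ap}
\partial_te+\Div\Big(e(Ue_1+[v]_\delta)-\St v-\ep\big(\tfrac12|v|^2+H'(\vr)\big)\nabla\vr\Big)
+\St:\nabla v\\
+\ep H''(\vr)|\nabla\vr|^2+\lambda|v|^k+v\cdot\nabla[q]_\delta+q\Div[v]_\delta=0,
\end{multline}
where $\St=\St(\nabla v)$ and $q=q(\vr)$. The last two terms cancel on integration,
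so the solution is global and obeys the energy bounds. Using also the equation for
$\vr\log\vr$, we get, uniformly in $\delta,\ep,\lambda$,
\begin{equation}\label{ap2}
\iint\Big(\lambda|v|^k+\ep(\vr^{-1}+\vr^{\gamma-2})|\nabla\vr|^2\Big)\le C .
\end{equation}

We let $\delta\to0$, then $\ep\to0$, then $\lambda\to0$. At each step the viscous
term in the energy balance is treated by (\ref{open}), (\ref{lsc}). The non-negative
terms $\ep H''|\nabla\vr|^2$ and $\lambda|v|^k$ are dropped. The limit of the
damping force need not be identified, since its norm in $L^{k'}$ is $O(\lambda^{1/k})$.

\emph{The limit $\delta\to0$.} By (\ref{ap2}) and the Aubin--Lions lemma, $\vr$
converges strongly and $p(\vr)$ is bounded in $L^{5/3}$. This suffices for the
equations, because $v\otimes\nabla\vr=\nabla(\vr v)-\vr\nabla v$. Tested by a
Lipschitz $\vp$, the last two terms of (\ref{ap}) give
\[
-\iint q\,[v\cdot\nabla\vp]_\delta+\iint q\,\big(\vp[\Div v]_\delta-[\vp\Div v]_\delta\big).
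\]
The commutator is $O(\delta)$ in $L^2$ and, by Friedrichs' lemma, bounded in $L^k$.
So the second integral tends to zero. The flux in (\ref{ap}) that carries the factor
$\ep$ is at most $C_\lambda\sqrt\ep$ in $L^1$, and we keep it as an error.

\emph{The limit $\ep\to0$.} Let $\Pi:\mathcal T\to\overline\Omega$ be the Lipschitz
map that is the identity on $\Omega$, keeps $(x_2,x_3)$, and is affine in $x_1$
outside $\Omega$. Define $F\ge\vr$ by $\iO F\xi=\int_{\mathcal T}\vr\,\xi\circ\Pi$.
Then $F$ is bounded in $L^\infty(L^\gamma)$. As $j$ is bounded in $L^2$,
$\partial_tF$ is bounded in $L^2((W^{1,2})^*)$. The test function $\mathcal BF$
therefore bounds $\vr$ in $L^{\gamma+1}((0,1)\times\Omega)$. Moreover
$\ep\nabla\vr\to0$ in $L^2$ and $\ep v\otimes\nabla\vr\to0$ in $L^1(L^{3/2})$. Strong
convergence of $\vr$ follows as in Proposition \ref{Ps}, since diffusion has the
favourable sign in the equation for $\vr\log\vr$. The limit density is transported
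rigidly outside $\Omega$, so (\ref{w1}) holds. As $k>\gamma+1$, the energy and its
fluxes converge in $\Omega$.

To deal with the exterior, let $\vp$ be admissible on $[s,\tau]$. Let $\psi(t)\ge0$
be Lipschitz and supported in $[s,\tau]$, with $\psi(\tau)=0$, and $\psi(s)=0$ if
$s>0$. Extend $\psi\vp$ evenly to $t<0$. Then extend it to $x_1<0$ and to $x_1>1$ as
a constant along the lines $x_1-Ut={\rm const}$, and multiply it by
$(1-(x_1-1)/h)_+$ for $x_1>1$. The resulting function $\tilde\vp$ on $\mathcal T$
satisfies $(\partial_t+U\partial_1)\tilde\vp\le0$ outside $\Omega$, where
$H(\vr_0)=0$. So Fatou's lemma applies to the exterior term. Letting $h\to0$ turns
this term into $U\int\!\int_\Gamma\psi\vp H(\vr_\Gamma)$. Finally let
$\psi\to1_{[s,\tau]}$. We obtain (\ref{w3}) when $\tau$ is a Lebesgue point of
$e:(0,1)\to L^1$ and $s$ is either $0$ or a Lebesgue point. Lower semicontinuity
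extends it to all $\tau$.

\emph{The limit $\lambda\to0$.} By (\ref{sig}), $W^{1,\sigma}\subset L^k$. So the
damping force does not affect (\ref{pr1}), and the proof of Proposition \ref{Ps} applies.
\end{proof}

\section{Synchronization with a regular flow}\label{S3}

Put $T_0=4/U$. Let $\X_{\rm reg}$ be the set of states with $\frac12\le\vr\le2$,
$\vr\in W^{1,6}$ and $v\in W^{1,\infty}$. This section proves the key step.

\begin{Proposition}\label{Pc}
There are $\ep,p_0>0$ and measures $\pi_T$, $T\in[T_0,T_0+1]$, concentrated on
$\X_{\rm reg}$ and of mass at least $p_0$, such that every martingale solution with
$\En(X_0)\le\ep$ satisfies
\[
\PP(X(T)\in A)\ge\pi_T(A)-p_0/4\quad\text{for all Borel sets }A\subset\X .
\]
\end{Proposition}

All constants below are uniform in $T\in[T_0,T_0+1]$.

\subsection{Regular flows}

\begin{Lemma}\label{Lr}
There is $\delta_0>0$ with the following property. To each $w\in C([0,T];E)$ with
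$|w|_T\le\delta_0$ one can assign a solution $(r,V)$, $V=Z+w$, of
\begin{equation}\label{r1}
\partial_tr+\Div(r\tilde u)=0,\qquad
r(\partial_tZ+\tilde u\cdot\nabla V)+\nabla p(r)=LV,\qquad\tilde u=Ue_1+V,
\end{equation}
with $r=1$ on $\Gamma_0$, $Z=0$ on $\partial\Omega$ and $(r,Z)(0)=(1,0)$, such that
\begin{equation}\label{r2}
\tfrac12\le r\le2,\qquad|V|\le\tfrac U2,\qquad
\|\nabla V\|_{L^\infty}+\|(\partial_tr,\nabla r)\|_{L^\infty(L^6)}
+\|(\partial_tZ,\nabla^2V)\|_{L^6(L^6)}\le C .
\end{equation}
Any two of these solutions satisfy
\begin{equation}\label{r3}
\|(r^1-r^2)(t)\|_2+\|(V^1-V^2)(t)\|_2\lesssim|w^1-w^2|_t .
\end{equation}
\end{Lemma}

\begin{proof}
For $\Lambda\ge1$, write $\|F\|_\Lambda=\|e^{-\Lambda t}F\|_{L^6((0,T)\times\Omega)}$.
Consider the fields $Z$ that vanish at $t=0$ and on $\partial\Omega$ and satisfy
$\|(\partial_tZ,\nabla^2Z,\Lambda Z)\|_\Lambda\le\delta_1$. Let
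$\delta_0\le\delta_1$. As $6>5$, the field $V=Z+w$ is $O(e^{\Lambda T}\delta_1)$ in
$L^\infty(W^{1,\infty})$, and this quantity will be small.

Solve $\partial_t\theta+\tilde u\cdot\nabla\theta=-\Div V$ by characteristics, with
$\theta=0$ at $t=0$ and on $\Gamma_0$, and put $r=e^\theta$. Then
$\theta=O(e^{\Lambda T}\delta_1)$, and $\nabla\theta=-U^{-1}e_1\Div V$ on
$\Gamma_0$. Differentiating the equation, first for smooth $V$, and using the trace
theorem, we get
\[
\frac{\rm d}{{\rm d}t}\|\nabla\theta\|_6^6\lesssim\|\nabla\theta\|_6^6+\|V\|_{W^{2,6}}^6 .
\]
Hence $\|\nabla\theta\|_\Lambda\lesssim\Lambda^{-1/6}\delta_1$ for large $\Lambda$.
By interpolation, $\|\nabla Z\|_\Lambda\lesssim\Lambda^{-1/2}\delta_1$.

Define $\hat Z$, with zero initial and boundary values, by
\[
\partial_t\hat Z-L\hat Z=Lw+(r^{-1}-1)LV-\tilde u\cdot\nabla V-p'(r)\nabla\theta .
\]
Maximal $L^6$ regularity for the Lam\'e operator \cite{DHP} gives, with a constant
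independent of $\Lambda$,
\[
\|(\partial_t\hat Z,\nabla^2\hat Z,\Lambda\hat Z)\|_\Lambda
\lesssim\delta_0+\Lambda^{-1/6}\delta_1+e^{\Lambda T}\delta_1^2 .
\]
Choose $\Lambda$ large, then $\delta_1$ small, then $\delta_0$ small. The map
$Z\mapsto\hat Z$ then preserves a weakly compact convex set. It is weakly
continuous, because weak convergence of $Z$ implies uniform convergence of $V$,
$\nabla V$ and $\theta$. So it has a fixed point, which satisfies (\ref{r2}).

For (\ref{r3}), subtract the equations for $\theta$ and the momentum equations, and
multiply by $\theta^1-\theta^2$ and $Z^1-Z^2$, respectively. By (\ref{r2}) and
$W^{1,2}\subset L^6$, the quantity $Y=\iO(|\theta^1-\theta^2|^2+r^1|Z^1-Z^2|^2)$
satisfies
\[
Y'\lesssim(1+\|\partial_tZ^2\|_3^2)\,Y+\|w^1-w^2\|_E^2 .
\]
Gronwall's lemma concludes the proof.
\end{proof}

Let $\mathcal A=\{w:|w|_T\le\delta_0\}$, and for $w\in\mathcal A$ put
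$\mathcal Y(w)=(r,rV)(T)$. We define
\[
\pi_T(A)=\PP\big(w\in\mathcal A,\ \mathcal Y(w)\in A\big),\qquad
p_0=\PP\big(|w|_{T_0+1}\le\delta_0\big).
\]
These depend only on the law of $w$. By (\ref{p5}), the path $t\mapsto-tf$ lies in
the support of the law of $W$. Hence
\begin{equation}\label{ball}
\PP(|w|_\tau\le\delta)>0\quad\text{for all }\tau,\delta>0,
\end{equation}
and in particular $p_0>0$.

\subsection{The weight and the feedback}

Fix an integer $N>\max\{M+1,1/\kappa\}$. We shall choose a large integer $n$, and
after that a small $\ep$. Let $J\ge1$ be arbitrary. \emph{Unless stated otherwise,
constants do not depend on $J$.} Put
\[
d=x_1+1-\tfrac12Ut,\qquad
\zeta=\big(\min\{1,\max\{d,2^{-J}\}\}\big)^{-N},\qquad\vp=\zeta^2,\qquad
\omega=|\nabla\log\zeta| .
\]
Then $\vp(0,\cdot)=1$ and $\vp(T,\cdot)=4^{JN}$ in $\Omega$. Since $\vp$ is a
non-increasing function of $d$ and $|V|\le U/2$,
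\begin{equation}\label{sign}
\partial_t\vp+\tilde u\cdot\nabla\vp\le0 .
\end{equation}

For $0\le j<J$, tile the layer $S_j=\{2^{-j-1}<d<2^{-j}\}$ by cubes $Q$ of side
$\ell_Q=\ell_j=2^{-j-1}/n$ in the variables $(d,x_2,x_3)$. These cubes move with the
front. We have $\omega\le N/(n\ell_j)$ on $S_j$, and $\omega=0$ a.e.\ outside the
layers. Let $\psi_Q\in C_c^\infty(Q)$ be obtained by translation and dilation from
one fixed nonzero function with values in $[0,1]$. Given a weak solution and a time
$t$, define
\[
\mathcal G(Y)=\sum_Q\ell_Q^{-5}\Big|\iO\vr Y\psi_Q\Big|^2,\qquad
\mathcal K(Y)=\zeta^{-1}\sum_Q\ell_Q^{-5}\psi_Q\iO\vr Y\psi_Q ,
\]
where the sums run over the cubes contained in $\Omega$ at time $t$. The cubes are
disjoint and $N\ge M+1$, so
\begin{equation}\label{cost}
\iO\vp\vr\,\mathcal K(\zeta y)\cdot y=\mathcal G(\zeta y),\qquad
\|\mathcal K(Y)\|_{W^{M,2}}^2\lesssim\sup_j\big(4^{-jN}\ell_j^{-2M-2}\big)\,\mathcal G(Y)
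\le C_n\,\mathcal G(Y).
\end{equation}

\begin{Lemma}\label{Lc}
One can choose $n$ so that the following holds for all small $\ep$. Suppose that
$\frac12\le r\le2$ and $\iO\vp|\vr-r|^2\le\sqrt\ep$ at time $t$. Then, for all
$y\in W^{1,2}_0$ and $Y=\zeta y$,
\begin{equation}\label{coer}
\iO\St(\nabla y):\nabla(\vp y)+\mathcal G(Y)\ge
c\big(\|\nabla Y\|_2^2+\|\omega Y\|_2^2+\mathcal G(Y)\big).
\end{equation}
If the assumption holds for all $t\in[0,\tau]$, then $\vp$ is admissible on $[0,\tau]$.
\end{Lemma}

\begin{proof}
Let $Q\subset\Omega$ be a cube of $S_j$. Then $\int_Q|\vr-r|^2\le\sqrt\ep\,4^{-jN}$,
which is a small multiple of $\ell_j^3$ once $\ep$ is small in terms of $n$. Thus
$\int\vr\psi_Q\gtrsim\ell_j^3$ and $\|\vr\|_{L^2(Q)}\lesssim\ell_j^{3/2}$. The mean
$Y_Q$ of $Y$ over $Q$ satisfies
\[
|Y_Q|\int\vr\psi_Q\le\Big|\int\vr Y\psi_Q\Big|+\|\vr\|_{L^2(Q)}\|Y-Y_Q\|_{L^2(Q)} .
\]
By Poincar\'e's inequality,
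\[
\ell_j^{-2}\|Y\|^2_{L^2(Q)}\lesssim\|\nabla Y\|^2_{L^2(Q)}+\ell_j^{-5}\Big|\int\vr Y\psi_Q\Big|^2 .
\]
If $Q$ meets $\partial\Omega$, the same bound holds on $Q\cap\Omega$ without the
last term, because $Y$ vanishes on $\partial\Omega$. Summing, we obtain with an
absolute constant
\[
\|\omega Y\|_2^2\le C(N/n)^2\big(\|\nabla Y\|_2^2+\mathcal G(Y)\big).
\]
On the other hand, the form $(A,A')\mapsto\St(A):A'$ is symmetric, so
\[
\iO\St(\nabla y):\nabla(\zeta^2y)
=\iO\Big(\St(\nabla Y):\nabla Y-\St(y\otimes\nabla\zeta):(y\otimes\nabla\zeta)\Big)
\ge\nu\|\nabla Y\|_2^2-C\|\omega Y\|_2^2 .
\]
This gives (\ref{coer}) for large $n$. Finally,
$\mathcal G(\zeta y)\le C_J\iO\vr|y|^2$ and $\|y\|_{W^{1,2}}\le C_J\|\nabla Y\|_2$.
So (\ref{coer}) implies (\ref{adm}), with a constant $K$ depending on $J$.
\end{proof}

From now on $n$ is fixed, and constants may depend on $N$ and $n$. Take a martingale
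solution with $\En(X_0)\le\ep$. We define the feedback $g$ by
\begin{equation}\label{loop}
g=\mathcal K(\zeta y),\qquad y=v-V,\qquad
(r,V)\text{ the regular flow driven by }\mathcal R\Big(w+\int_0^{\cdot}g\Big).
\end{equation}
Here $\mathcal R$ is the projection of $E$ onto its closed ball of radius
$\delta_0$, applied at each time. The field $\mathcal K(\zeta y)$ depends on the
weak solution only through $X(t)$. It is a Lipschitz function of $V(t)\in L^2$, with
values in $W_0^{M,2}$. By (\ref{r3}), relation (\ref{loop}) is a Volterra equation
for $g$ with a Lipschitz right-hand side, the constant depending on $J$ and on the
path. Picard iteration gives a unique bounded solution on $[0,T]$, and this solution
is progressively measurable.

The processes
\[
I_1(t)=\iO\vp|\vr-r|^2(t)+\int_0^t\|g\|_{W^{M,2}}^2,\qquad
I_2(t)=\int_0^t\!\!\iO\omega\vp\,\big(\vr|y|^2+\vr^\gamma1_{\{\vr>4\}}\big)|y|
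\]
are continuous and adapted, with $I_1(0)\lesssim\ep$. Put
\[
\tau_*=T\wedge\inf\{t:I_1(t)\ge\sqrt\ep\ \text{ or }\ I_2(t)\ge\ep\},\qquad
\tilde w(t)=w(t)+\int_0^{t\wedge\tau_*}g .
\]

\subsection{Relative energy}

Let $\mathfrak e=\frac12\vr|y|^2+H(\vr|r)$.

\begin{Lemma}\label{Ls}
If $\ep$ is small, then on the event $\{\tilde w\in\mathcal A\}$ we have $\tau_*=T$
and $\iO\mathfrak e(T)\le4^{-JN}$.
\end{Lemma}

\begin{proof}
On this event, $\mathcal R$ acts as the identity up to time $\tau_*$. Also
$|w|_T\le\delta_0+1$, so the energy bounds hold with fixed constants. By Lemma
\ref{Lc}, $\vp$ is admissible on $[0,\tau_*]$.

\emph{Step 1: the inequality.} On $[0,\tau_*]$ the field $\bar Z=V-w$ is absolutely
continuous in time, $y=z-\bar Z$, and
\begin{equation}\label{Zbar}
\partial_t\bar Z+u\cdot\nabla V=y\cdot\nabla V+r^{-1}\big(LV-\nabla p(r)\big)+g,\qquad
\partial_tr+u\cdot\nabla r=y\cdot\nabla r-r\Div V .
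\end{equation}
We have
\[
\mathfrak e=e-\vr z\cdot\bar Z+\vr\big(\tfrac12|\bar Z|^2-H'(r)\big)+q(r).
\]
Accordingly, we add three identities to (\ref{w3}): equation (\ref{w2}) tested by
$-\vp\bar Z$; equation (\ref{w1}) with $b(\vr)=\vr$, tested by
$\vp(\frac12|\bar Z|^2-H'(r))$; and the divergence theorem for
$\partial_t(\vp q(r))+\Div(\vp q(r)u)$. These test functions are permitted by
(\ref{r2}) and density. We then insert (\ref{Zbar}) and $H''(r)=p'(r)/r$. The two
terms $\pm r^{-1}(\vr-r)y\cdot\nabla p(r)$ cancel, and for $\tau\le\tau_*$ we get
\begin{align}
&\Big[\iO\vp\mathfrak e\Big]_0^\tau+U\int_0^\tau\!\!\int_\Gamma\vp H(\vr_\Gamma|r)
+\int_0^\tau\!\!\iO\Big(\St(\nabla y):\nabla(\vp y)+\vp\vr\,g\cdot y\Big)\notag\\
&\quad\le\int_0^\tau\!\!\iO\Big(\mathfrak e\,(\partial_t\vp+\tilde u\cdot\nabla\vp)
+\big(\mathfrak e+p(\vr)-p(r)\big)\,y\cdot\nabla\vp\Big)\label{rel}\\
&\qquad-\int_0^\tau\!\!\iO\vp\Big(\vr(y\cdot\nabla V)\cdot y
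+\big(p(\vr)-p(r)-p'(r)(\vr-r)\big)\Div V+\frac{\vr-r}{r}\,LV\cdot y\Big).\notag
\end{align}

\emph{Step 2: the quadratic terms.} By (\ref{p4}), for $\frac12\le r\le2$,
\begin{gather*}
|\vr-r|^2+\vr^\gamma1_{\{\vr>3\}}+|p(\vr)-p(r)-p'(r)(\vr-r)|\lesssim H(\vr|r),\\
H(\vr|r)+|p(\vr)-p(r)|\lesssim|\vr-r|+\vr^\gamma1_{\{\vr>4\}} .
\end{gather*}
Put $Y=\zeta y$. By (\ref{sign}) and (\ref{r2}), the right-hand side of (\ref{rel})
is at most
\[
CI_2(\tau)+C\int_0^\tau\Big[\iO\vp\mathfrak e
+\Big(\iO\vp\mathfrak e\Big)^{1/2}\big(\|\omega Y\|_2+\|LV\|_3\|Y\|_6\big)\Big].
\]
On the left-hand side we use (\ref{cost}) and (\ref{coer}). Recall that
$\iO\vp\mathfrak e(0)=\En(X_0)\le\ep$ and $I_2(\tau_*)\le\ep$. The inequalities of
Young and Gronwall yield
\begin{equation}\label{main}
\sup_{t\le\tau_*}\iO\vp\mathfrak e+\int_0^{\tau_*}\!\!\int_\Gamma\vp H(\vr_\Gamma|r)
+\int_0^{\tau_*}\big(\|Y\|_6^2+\mathcal G(Y)\big)\le C\ep .
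\end{equation}
Together with (\ref{cost}), this gives $I_1\le C\ep$ on $[0,\tau_*]$.

\emph{Step 3: the fluxes.} Let $0\le j<J$ and $h_j=4^{-jN}\ep$. All norms are now
taken over $t\le\tau_*$. On $\{d\le2^{1-j}\}$ we have $\vp\gtrsim4^{jN}$. By
(\ref{main}), the norms $\|\sqrt\vr\,y\|_{L^\infty(L^2)}$ and $\|y\|_{L^2(L^6)}$
over this set are $O(h_j^{1/2})$. Since $\sqrt\vr$ is bounded in $L^\infty(L^6)$,
\[
\iint_{S_j}\vr|y|^3\lesssim h_j^{3/2}.
\]
Next apply (\ref{pr2}) with a function $\chi(d)$ equal to $1$ for $d\le2^{-j}$ and
to $0$ for $d\ge2^{1-j}$. Its Lipschitz norm is $O(2^j)$, and $h\lesssim h_j$ by
(\ref{main}). Therefore
\[
\iint_{S_j}\vr^\gamma1_{\{\vr>4\}}|y|\lesssim2^jh_j^{1/2+\kappa}h_j^{1/2}.
\]
On $S_j$ we have $\omega\vp\lesssim2^j4^{jN}$. As $\kappa<\frac12$ and $N\kappa>1$,
\[
I_2(\tau_*)\lesssim\sum_{j\ge0}4^j4^{jN}h_j^{1+\kappa}
=\ep^{1+\kappa}\sum_{j\ge0}4^{j(1-N\kappa)}\lesssim\ep^{1+\kappa}.
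\]

For small $\ep$, neither $I_1$ nor $I_2$ has reached its threshold at time $\tau_*$.
Thus $\tau_*=T$. The last assertion follows from (\ref{main}), since
$\vp(T,\cdot)=4^{JN}$.
\end{proof}

\subsection{Conclusion}

By (\ref{p5}) and the definition of $\tau_*$, we have
$\int_0^{\tau_*}\|g\|_{\mathcal H}^2\lesssim\sqrt\ep$ almost surely. Girsanov's
theorem and Pinsker's inequality give
$\dTV(\operatorname{law}\tilde w,\operatorname{law}w)\le C\ep^{1/4}$. By Lemma
\ref{Ls},
\[
\|X(T)-\mathcal Y(\tilde w)\|_1\lesssim2^{-JN}\quad\text{on }\{\tilde w\in\mathcal A\}.
\]
Hence, for every $F:\X\to[0,1]$ that is Lipschitz in the $L^1$ norm,
\[
\EE F(X(T))\ge\EE\big[1_{\mathcal A}(\tilde w)F(\mathcal Y(\tilde w))\big]-C_F2^{-JN}
\ge\int F\,{\rm d}\pi_T-C\ep^{1/4}-C_F2^{-JN}.
\]
Let $J\to\infty$. The $L^1$ norm generates the Borel sets of $\X$, so by regularity
of measures the resulting inequality holds for $F=1_A$. Choosing $\ep$ with
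$C\ep^{1/4}\le p_0/4$ proves Proposition \ref{Pc}.\qed

\section{Long time behaviour under stochastic forcing}\label{S4}

\subsection{Markov selections}

Let $\mathcal C(X_0)$ be the set of martingale solutions starting from $X_0$. We
first show that it is not empty. Put $w_n(t)=w(\lfloor nt\rfloor/n)$. By Remark
\ref{R1}(c), a weak solution driven by $w_n$ is obtained by concatenating the
solutions of Proposition \ref{Pe}, keeping $(\vr,\vr z)$ continuous at the jumps.
This solution is Borel and adapted to $w$. By Proposition \ref{Ps}, the laws of
$(w,\vr_n,\vr_nz_n,\int_0^\cdot v_n)$ are tight, and every limit is carried by weak
solutions. Independence of the increments of $w$ from the past is preserved in the
limit. So every limit belongs to $\mathcal C(X_0)$. The same argument shows that the
convex sets $\mathcal C(X_0)$ are compact and upper semicontinuous in $X_0$.

Remark \ref{R1}(c), Fubini's theorem and the independence of increments give two
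further properties of every $\PP\in\mathcal C(X_0)$.
\begin{enumerate}
\item[(R)] For a.a.\ $s$, the conditional law of the shifted path given
$\mathcal F_s$ belongs almost surely to $\mathcal C(X(s))$. We call such an $s$ a
\emph{restart time}.
\item[(C)] Continuing $\PP$ after time $s$ by a measurable choice from
$\mathcal C(X(s))$ gives an element of $\mathcal C(X_0)$.
\end{enumerate}

We can now run Krylov's procedure as in \cite[Chapter 12]{SV} and \cite{FR}. Fix a
countable measure-determining family of bounded $W^{-2,2}$-continuous functions on
$\X$. Let $(\lambda_k,F_k)$ enumerate the pairs formed by a positive rational and a
function of this family. Put $\mathcal C_0=\mathcal C$, and let $\mathcal C_k(X_0)$
be the set of maximizers in $\mathcal C_{k-1}(X_0)$ of
\[
\mathcal J_k(\PP)=\EE\int_0^\infty e^{-\lambda_kt}F_k(X(t))\,{\rm d}t .
\]
These sets are nonempty, compact, and Borel in $X_0$.

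Property (R) passes from $\mathcal C_{k-1}$ to $\mathcal C_k$, with the same restart
times. Otherwise, continuing by a measurable choice from $\mathcal C_k(X(s))$ would
keep $\mathcal J_1,\dots,\mathcal J_{k-1}$ and increase $\mathcal J_k$. By
uniqueness of Laplace transforms, the law of $X(t)$ is the same for all elements of
$\bigcap_k\mathcal C_k(X_0)$. Hence any Borel selection from this intersection
satisfies (\ref{mark}). This proves Theorem \ref{T1}(i).

\subsection{Uniqueness of the invariant measure}

\begin{Lemma}\label{Li}
Given $R,\ep>0$, there is $T_1$ with the following property. For every $T\ge T_1$
there is $\delta>0$ such that, for any weak solution and any $s\in[T_1,T]$,
\[
\En(X_0)\le R\ \text{ and }\ |w|_s\le\delta\quad\Longrightarrow\quad\En(X(s))\le\ep .
\]
\end{Lemma}

\begin{proof}
Let $\delta\le1/T\le1$. By (\ref{ub}), the energy bounds hold on $[0,s]$ with a
constant depending only on $R$. Take $b\ge0$ of class $C^1$, vanishing only at $1$
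and constant for large $\vr$. Testing (\ref{w1}) by $1-x_1$, we get
\[
U\int_0^s\!\!\iO b(\vr)\lesssim1+\int_0^sD^{1/2}\le C_R\sqrt s .
\]
By (\ref{pr1}) on unit intervals, $\int_0^s\!\iO H(\vr)^{4/3}\le C_Rs$. These two
bounds imply that $s^{-1}\int_0^s\!\iO H(\vr)$ is uniformly small for large $s$.
Moreover $\int_0^s\!\iO\vr|z|^2\le C_R$. So for large $T_1$ we have
$\iO e\le\ep/4$ on a subset of $(0,s)$ of positive measure. It remains to apply
(\ref{ub}) from a time in this set and to take $\delta$ small.
\end{proof}

Take $\ep$ from Proposition \ref{Pc}, and let $T\ge T_1+T_0+1$ and $t\in[T,T+1]$.
Consider two martingale solutions $\PP,\PP'$ with initial energies at most $R$.
Choose a common restart time $s\in[t-T_0-1,t-T_0]$. By Lemma \ref{Li} and
(\ref{ball}), each solution satisfies $\En(X(s))\le\ep$ with probability at least
some $p_1=p_1(R,T)>0$. Then (R) and Proposition \ref{Pc} give
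\begin{equation}\label{doe}
\PP(X(t)\in A)\ge p_1\big(\pi_{t-s}(A)-p_0/4\big),
\end{equation}
and likewise for $\PP'$. Hence $\PP(X(t)\in A)+\PP'(X(t)\notin A)\ge p_0p_1/2$. This
is the estimate in Theorem \ref{T1}(ii), with $\alpha=p_0p_1/2$.

Suppose that a selection has two different invariant measures. The normalized
positive and negative parts of their difference are then mutually singular invariant
measures. Both charge $\{\En\le R\}$ for large $R$, so by the estimate just proved
their images under $P_T$ overlap. This contradiction completes the proof of (ii).

\subsection{Bounds uniform in time}

The total mass is not conserved, so it cannot be used to control the mean pressure.
We use instead the fact that the incoming fluid has low pressure.

\begin{Lemma}\label{Ld}
Every weak solution satisfies
\[
\operatorname*{ess\,inf}_{0<t<1}\big(1+\En(X(t))\big)\lesssim
\sup_{t\le1}\big(1+\En(X(t))\big)^{1/\gamma}\Big(1+|w|_1^2+\int_0^1D\Big)^2 .
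\]
\end{Lemma}

\begin{proof}
Let $b(\vr)=(2-\vr)_+^2$, $\chi=t^2(1-t)^2$ and $\Theta(t)=\chi(t)\iO b(\vr)$. Note
that $b+|\vr b'|\lesssim\sqrt b$ and $\chi+|\chi'|\lesssim\sqrt\chi$. Testing
(\ref{w1}) by $\chi(t)(1-x_1)$ gives
\[
U\int_0^1\chi\lesssim\int_0^1\Theta^{1/2}(1+D)^{1/2},\qquad\text{whence}\qquad
\int_0^1\Theta\gtrsim\Big(1+\int_0^1D\Big)^{-1}.
\]
The function $pb$ is bounded, and
$\En(X)\lesssim1+\iO p(\vr)+\|\vr\|_\gamma D$. So Lemma \ref{Lp} yields
\[
\int_0^1\Theta\,\big(1+\En(X)\big)\lesssim
\big(1+\sup_{t\le1}\|\vr\|_\gamma\big)\Big(1+|w|_1^2+\int_0^1D\Big).
\]
Dividing by $\int_0^1\Theta$ proves the lemma.
\end{proof}

\begin{Proposition}\label{Pl}
Let $\gamma>5$. There are $\beta,C,K>0$ such that
$\V(X)=\exp\big(\beta(1+\En(X))^{1-2/\gamma}\big)$ satisfies, for every martingale
solution,
\[
\EE\,\V(X(t))\le C2^{-t/2}\,\V(X_0)+K,\qquad t\ge0 .
\]
\end{Proposition}

\begin{proof}
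Write $\En(X)=\iO e+\iO\vr z\cdot w+\frac12\iO\vr|w|^2$. By (\ref{w3}) with
$\vp=1$, the first term agrees a.e.\ with a function of bounded variation. Let
$\En^+(t)$ be the resulting right-continuous version of $\En(X(t))$. Then
$\En^+(t)\ge\En(X(t))$ for all $t$, with equality for a.a.\ $t$ and for $t=0$. We
pass to the usual augmentation of the filtration.

By (\ref{w1}) and (\ref{w2}), the other two terms are a linear and a quadratic
function of $w$ whose coefficients are adapted and absolutely continuous in time.
Apply It\^o's formula to them and add (\ref{w3}). All terms containing $\nabla w$
cancel, and we obtain
\[
{\rm d}\En^+\le\Big(-\nu D+\iO\vr v\cdot f+C\iO\vr\Big){\rm d}t+\iO\vr v\cdot{\rm d}W .
\]
Put $R=(1+\En^+)^{1/\gamma}$ and $G=(1+\En^+)^{1-2/\gamma}$. We have
$\|\vr v\|_1\lesssim RD^{1/2}$, and $G$ is an increasing concave function of
$\En^+$. Hence there is a continuous local martingale $\mathcal M$ with
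\[
{\rm d}G\le(C-2cR^{-2}D)\,{\rm d}t+{\rm d}\mathcal M,\qquad
c'\,{\rm d}\langle\mathcal M\rangle\le cR^{-2}D\,{\rm d}t .
\]
For a stopping time $s\le2$, let $\xi_s\ge0$ be the supremum over $t\in[s,2]$ of the
increment of $\mathcal M-c'\langle\mathcal M\rangle$ on $[s,t]$. The exponential
martingale inequality gives $\PP(\xi_s>x)\le e^{-2c'x}$, and
\begin{equation}\label{G}
G(t)+c\int_s^tR^{-2}D\le G(s)+C_1+\xi_s,\qquad s\le t\le2 .
\end{equation}

Assume that $G(0)\ge C_1$. Let $\tau=2\wedge\inf\{t:G(t)\le G(0)/2\}$ and
$t\in[1,2]$. There are three cases.
\begin{itemize}
\item If $\xi_0>G(0)$, then $G(t)\le C_1+2\xi_0$.
\item If $\tau\le1$, then $G(t)\le G(0)/2+C_1+\xi_\tau$.
\item Otherwise $G(0)/2\le G\le3G(0)$ on $[0,1]$, so $R$ is comparable to $R(0)$
there. Lemma \ref{Ld} gives $1+|w|_1^2+\int_0^1D\gtrsim R(0)^{(\gamma-1)/2}$, and we
insert this into (\ref{G}).
\end{itemize}
In every case,
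\[
G(t)\le G(0)-\min\big\{\tfrac12G(0),\,cR(0)^{(\gamma-5)/2}\big\}
+C\big(1+\xi_0+\xi_\tau+|w|_1^2\big).
\]
The minimum tends to infinity with $G(0)$. By Fernique's theorem and the tail bound
for $\xi_s$, the last term has a bounded exponential moment of some small order
$\beta$. For bounded $G(0)$ we use (\ref{G}) directly. Therefore
\[
\EE\,\V(X(t))\le\tfrac12\V(X_0)+\tfrac12K\quad(1\le t\le2),\qquad
\EE\,\V(X(t))\le C\V(X_0)\quad(0\le t\le2).
\]
For $t>2$, choose a restart time in $[t-2,t-1]$ and iterate.
\end{proof}

\subsection{Conclusion}

We use the contraction argument of Hairer and Mattingly \cite{HM}. Choose $T$ so
large that $C2^{-T/2}\le\frac12$ in Proposition \ref{Pl}, and that Theorem
\ref{T1}(ii) applies on $\{\V\le8K\}$. Put $\vartheta=\alpha/(2K)$, and for a signed
measure $\pi$ let $\|\pi\|=\int(1+\vartheta\V)\,{\rm d}|\pi|$.

Let $t\in[T,T+1]$ and $\Sigma=\V(X)+\V(X')$. Then
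\[
\|P_t(X,\cdot)-P_t(X',\cdot)\|\le
\begin{cases}
2+\frac34\vartheta\Sigma&\text{if }\Sigma\ge8K,\\
2-\alpha+\frac12\vartheta\Sigma&\text{if }\Sigma<8K .
\end{cases}
\]
Both bounds are at most $q_0(2+\vartheta\Sigma)$ for some $q_0<1$. Integrating
against the positive and negative parts of $\pi$, we find that
$\|\pi P_t\|\le q_0\|\pi\|$ whenever $\pi(\X)=0$.

Fix $X,X'\in\X$ and $h\ge0$, and let $\pi^t=P_{t+h}(X,\cdot)-P_t(X',\cdot)$. By
(\ref{mark}), $\pi^t=\pi^sP_{t-s}$ for a.a.\ $s<t$. Choose such an $s$ in
$[t-T-1,t-T]$ and iterate. Proposition \ref{Pl} controls the last step, so
\[
\|P_{t+h}(X,\cdot)-P_t(X',\cdot)\|\le Ce^{-ct}\big(\V(X)+\V(X')\big)
\quad\text{uniformly in }h .
\]
Thus $P_t(X,\cdot)$ converges, at the rate asserted in (iii), to a probability
measure $\mu$ that does not depend on $X$. Finally, let $s\to\infty$ outside the
exceptional set in $P_s(X,\cdot)P_t=P_{s+t}(X,\cdot)$. This gives $\mu P_t=\mu$, and
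Theorem \ref{T1} is proved.\qed

\section{Applications}\label{S5}

\begin{Example}
Let $(\phi_k)$ be an orthonormal basis of $L^2(\Omega;\R^3)$ formed by
eigenfunctions of the Dirichlet Laplacian, with eigenvalues $\lambda_k$. Let $W_k$
be independent real Brownian motions, and put $W=\sum_ka_kW_k\phi_k$. Hypothesis
(\ref{p5}) holds for every $f$ in the domain of $(-\Delta)^{3/2}$, provided that
\[
\sum_ka_k^2\lambda_k^3<\infty,\qquad|a_k|\ge c\lambda_k^{-M/2}\quad\text{for some }c,M>0 .
\]
The upper and lower bounds on the spectrum need not match, and the amplitude is
arbitrary.
\end{Example}

We end by verifying the ergodic hypothesis for every initial state. It follows that
the flow is regular for a positive fraction of the time, even if the initial density
is unbounded, is discontinuous, or vanishes on an open set.

\begin{Corollary}
Let $\gamma>5$, and fix a Markov selection with invariant measure $\mu$. For every
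$X_0\in\X$ and every bounded Borel function $F$ on $\X$,
\[
\lim_{T\to\infty}\frac1T\int_0^TF(X(t))\,{\rm d}t=\int_\X F\,{\rm d}\mu\qquad
\PP_{X_0}\text{-a.s.}
\]
Moreover, $\mu(\X_{\rm reg})>0$.
\end{Corollary}

\begin{proof}
We may assume that $\int F\,{\rm d}\mu=0$. By (\ref{mark}), Theorem \ref{T1}(iii)
and Proposition \ref{Pl},
\[
\big|\EE\,F(X(s))F(X(t))\big|\lesssim e^{-c(t-s)}\,\V(X_0)\quad\text{for a.a. }s<t .
\]
So the second moment of the time average is $O(1/T)$. The Borel--Cantelli lemma
gives almost sure convergence along $T=n^2$, and this suffices because $F$ is
bounded.

By Proposition \ref{Pl}, or simply because the energy is finite on $\X$, we have
$\mu(\En\le R)>0$ for some $R$. Integrating (\ref{doe}) with $A=\X_{\rm reg}$
against $\mu$ gives $\mu(\X_{\rm reg})\ge\frac34p_0p_1\,\mu(\En\le R)>0$.
\end{proof}

\end{document}
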